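# Exact multiple change-point detection in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The optimal partition of a sequence into constant segments has been computed by quadratic-time dynamic programming since Fisher and Bellman. We compute it exactly in $O(n\log^2 n)$ worst-case time for univariate least squares, and in near-linear worst-case time for Bernoulli, Poisson and similar likelihoods. For categorical sequences over any fixed alphabet, and Gaussian sequences in any fixed dimension, we compute it exactly in expected time $n\,\mathrm{polylog}(n)$. This second result holds for logarithmic penalties and non-degenerate noise, with no assumption on the number, size or shape of the changes. Its proof also shows that functional pruning keeps only polylogarithmically many candidates in expectation.

## 1. Introduction

Let $y_1,\dots,y_n\in\mathbb R^d$. For $0\le i<j\le n$ put

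$$S_j=\sum_{l\le j}y_l,\qquad \bar y(i,j)=\frac{S_j-S_i}{j-i},\qquad R(i,j)=\sum_{i<l\le j}|y_l-\bar y(i,j)|^2 .$$

The *penalized problem* is to minimize

$$\sum_{k=1}^{D}R(i_{k-1},i_k)+\beta D \tag{1}$$

over all $D$ and all $0=i_0<\dots<i_D=n$. It is known as optimal partitioning, or the one-dimensional Potts problem. The *$K$-segment problem*, or V-optimal histogram problem, fixes $D=K$.

For maximum likelihood in a one-parameter exponential family, $R(i,j)$ is replaced by

$$-(j-i)\,\varphi(\bar y(i,j)) \tag{2}$$

with $\varphi$ convex. Bernoulli data give $\varphi(x)=x\ln x+(1-x)\ln(1-x)$, and Poisson data give $\varphi(x)=x\ln x-x$. Univariate least squares is equivalent to $\varphi(x)=x^2$.

Akakpo [1] studies penalized least squares for independent letters from an $r$-letter alphabet, coded as indicator vectors. Searching all partitions is too slow for DNA sequences, so she restricts the search to dyadic partitions and adds a second stage to remove spurious cuts. Many other fast methods likewise give up exact optimization. We show that near-linear time does not require this sacrifice.

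### Previous results

- **Exact algorithms.** Dynamic programming takes $O(n^2)$ time for the penalized problem and $O(Kn^2)$ for $K$ segments [2–5]. Inequality pruning (PELT [6]), functional pruning (pDPA and FPOP [7, 8]) and their successors [9, 10] are often much faster in practice, but do not improve the worst case. Near-linear exact algorithms are known for monotone data [11].
- **Approximation.** Multiplicative $(1+\epsilon)$-approximations take near-linear time, with polynomial dependence on $1/\epsilon$ [12, 13]. For $d=1$, Miller, Peng, Schwartz and Tsourakakis [13] obtain additive error $\epsilon$ in time $\tilde O(n^{3/2}\log(U/\epsilon))$, where $U$ bounds the data. They leave a faster exact algorithm open. Their method, combined with standard ray shooting, gives exact time $O(n^{4/3+\delta})$ (Section 4).
- **Random data.** PELT takes linear expected time under assumptions that make the number of changes proportional to $n$ [6]. For the single-change likelihood-ratio statistic, polylogarithmic bounds on the expected number of candidates are known for data with at most one change [14, 15]. I know of no such bound for (1) with an arbitrary signal, even for $d=1$.

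### New results

We count arithmetic operations, square roots and comparisons on real numbers at unit cost.

**Theorem 1 (one parameter, worst case).** Let $d=1$.

(a) The least-squares penalized problem can be solved exactly and deterministically in $O(n\log^2 n)$ time and $O(n)$ space. The $k$-segment problems for all $k\le K$ can be solved in total time $O(Kn\log^2 n)$.

(b) Let the $y_l$ be integers in $[0,U]$, and let $\varphi:[0,U]\to\mathbb R$ be strictly convex. With cost (2), the two problems can be solved exactly with $O(n\log^5(nU))$ and $O(Kn\log^5(nU))$ operations and evaluations of $\varphi$.

In higher dimension we consider two models with independent observations.

- **(Cat)** Each $y_l$ is the indicator vector of a random letter in $\{1,\dots,r\}$. The laws of the letters are arbitrary, except that each letter has probability at least $\kappa$ at each position. We identify the affine hull of the indicator vectors isometrically with $\mathbb R^d$, where $d=r-1$.
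- **(Gau)** $y_l\sim N(f_l,I_d)$ with arbitrary $f_1,\dots,f_n\in\mathbb R^d$. Here we set $\kappa=1$.

**Theorem 2 (any dimension, any signal).** Fix $d$ and assume (Cat) or (Gau). Let $\beta\ge1$ and

$$\Lambda=\lceil\max(100,\ \beta,\ 1/\kappa,\ \log_2 n)\rceil .$$

There is a deterministic algorithm that, given $\Lambda$, always returns an exact minimizer of (1), and has expected running time $O_d(n\Lambda^{Cd})$. Here $C$ is an absolute constant. Moreover, at every step, the expected number of candidates surviving exact functional pruning is $O_d(\Lambda^{Cd})$.

For the usual penalties $\beta\asymp\log n$ and fixed $\kappa$, the expected time is $n\,\mathrm{polylog}(n)$. This covers exhaustive search in Akakpo's model with letter probabilities bounded below, including four-letter DNA sequences. For $d=1$ it also bounds the expected time of FPOP itself, whose work per step is linear in the number of candidates.

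The last result is a complement. It indicates why Theorem 2 is not a worst-case statement.

**Theorem 3 (higher dimension, worst case).**

(a) For fixed $d$ and $\delta>0$, problem (1) can be solved exactly in time $O(n^{2-2/(k+1)+\delta})$, where $k=\lfloor(d+3)/2\rfloor$. For four letters this is $O(n^{3/2+\delta})$.

(b) Deciding whether two sets of $N$ points in $\mathbb R^{p}$ contain a pair, one point from each, at distance greater than a given number reduces in linear time to (1) with $n=2N+2$ and $d=p+6$.

## 2. Proof of Theorem 1

Functional pruning writes the optimal value as a function of the last segment's parameter $\theta$. This function has $O(n)$ pieces [7], and scanning them at each step is what costs quadratic time. We show that, if time is run backwards, a piece that becomes useless stays useless. The remaining pieces can then be searched by bisection.

### 2.1 Reduction to a batch problem

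Both problems reduce to the recurrence

$$V_j=\max_{0\le i<j}\big\{w_i+(j-i)\varphi(\bar y(i,j))\big\}. \tag{3}$$

For the penalized problem, $V_0=0$ and $w_i=V_i-\beta$. For $K$ segments we solve (3) $K$ times, taking $w$ from the previous round and ignoring indices with $w_i=-\infty$. The maximizing indices give the partition.

In the *batch problem* we are given at most $m$ *sites* $i$ with known $w_i$, and at most $m$ *queries* $j$, each later than every site. For each query we must find the site maximizing the expression in (3).

To solve (3) on a range of indices, first solve it recursively on the left half. Next solve the batch problem with the left half as sites and the right half as queries. Then recurse on the right half, keeping the best value found for each $j$. Every $w_i$ is final before it is used. An $O(m\log m)$ batch algorithm therefore gives total time $O(n\log^2n)$.

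### 2.2 Pieces

Only the values of $\varphi$ at segment means matter. We may therefore assume

$$\varphi(x)=\max_{\theta\in\Theta}\{\theta x-A(\theta)\}, \tag{4}$$

where $\Theta\subset\mathbb R$ is compact and every $\theta\in\Theta$ attains the maximum at some point $x=\mu(\theta)$.

For part (a), take $\Theta=[2\min y_l-1,\,2\max y_l+1]$, $A(\theta)=\theta^2/4$ and $\mu(\theta)=\theta/2$. For part (b), $\Theta$ is a finite set constructed in Section 2.5. In both cases $A(\theta)=\sup_x\{\theta x-\varphi(x)\}$ on $\Theta$, so $A$ is the restriction of a convex function.

For a given batch, define

$$\psi_i(\theta)=w_i-\theta S_i+A(\theta)\,i,\qquad G(\theta)=\max_i\psi_i(\theta),\qquad L_\theta(t,s)=\theta s-A(\theta)t+G(\theta).$$

Exchanging two maxima shows that the answer to query $j$ is $\max_\theta L_\theta(j,S_j)$.

Assign each $\theta$ to the smallest site attaining $G(\theta)$. For $i<k$, the function $\psi_i-\psi_k$ is concave, so $\{\psi_i\ge\psi_k\}$ is an interval of $\Theta$. The sequence of owners along $\Theta$ thus contains no alternation of two sites of length four. By the Davenport–Schinzel bound it has at most $2m-1$ maximal runs.

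Call these runs *pieces*. When $\Theta$ is an interval, discard the one-point runs and take the closures of the others. We obtain compact sets $\Theta_1,\dots,\Theta_p$ covering $\Theta$, with

$$\max\Theta_a\le\min\Theta_{a+1},\qquad \max\Theta_a<\min\Theta_{a+2}.$$

On $\Theta_a$ we have $G=\psi_{i(a)}$ for a single site $i(a)$. Put

$$g_a(t,s)=\max_{\theta\in\Theta_a}L_\theta(t,s).$$

If $a$ maximizes $g_a(j,S_j)$, then $i(a)$ is an optimal site for query $j$.

### 2.3 The structural lemma

For $a<b<c$, say that $b$ is *needed between $a$ and $c$ at time $t$* if

$$g_b(t,s)>\max\{g_a(t,s),\,g_c(t,s)\}\quad\text{for some }s\in\mathbb R .$$

Call such an $s$ a witness.

**Lemma 4.** Let $a<b<c$.

1. If $b$ is needed at time $t$, it is needed at every later time.
2. If $b$ is needed at time $t$ and $g_b(t,s)\le g_a(t,s)$, then $g_c(t,s)<g_b(t,s)$.
3. The equation $g_a(t,s)=g_c(t,s)$ has a unique solution $s^*$. The piece $b$ is needed at time $t$ if and only if $g_b(t,s^*)>g_a(t,s^*)$.

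*Proof.* (1) Let $s$ be a witness, and let $\theta\in\Theta_b$ attain $g_b(t,s)$. Move from $(t,s)$ in the direction $(1,\mu(\theta))$. Each $L_{\theta'}$ changes at rate $\theta'\mu(\theta)-A(\theta')$. By the definition of $\mu(\theta)$, this rate is largest for $\theta'=\theta$. So $L_\theta$, and hence $g_b$, stays strictly above $g_a$ and $g_c$ along the whole ray.

For the other two parts, note that all difference quotients of $g_a(t,\cdot)$ lie in $[\min\Theta_a,\max\Theta_a]$. Hence $g_b-g_a$ and $g_c-g_b$ are nondecreasing in $s$. Also $g_c-g_a$ is continuous, with difference quotients at least $\min\Theta_c-\max\Theta_a>0$, so it has a unique zero $s^*$.

(2) Let $s_0$ be a witness. The function $g_b-g_a$ is positive at $s_0$ and nonpositive at $s$, so $s<s_0$. The function $g_c-g_b$ is negative at $s_0$, hence also at $s$.

(3) Let $s_0$ be a witness. If $s_0\le s^*$, then $g_b>g_a$ at $s^*$. If $s_0\ge s^*$, then $g_b>g_c=g_a$ at $s^*$. Conversely, the stated inequality makes $s^*$ a witness. ∎

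### 2.4 The backward sweep

The algorithm uses three primitives:

- **P1:** find the interval $\{\theta:\psi_i(\theta)\ge\psi_k(\theta)\}$ for $i<k$;
- **P2:** evaluate $g_a(t,s)$;
- **P3:** find $s^*$ in Lemma 4(3).

Compute the pieces by splitting the sites into two halves and merging the two envelopes. A merge is linear in the number of pieces, so this takes $O(m\log m)$ steps and calls to P1.

Store the pieces in order in a balanced search tree, with links between neighbours. Process the query times in *decreasing* order.

For each interior element of the list, maintain its *deadline*. This is the largest query time, not exceeding the current one, at which the element is not needed between its current neighbours. It is $-\infty$ if there is no such time. By Lemma 4(1) and (3), bisection finds a deadline with $O(\log m)$ primitive calls. Keep the deadlines in a priority queue.

At query time $j$, do the following.

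1. While some element has deadline $j$, delete it and recompute the deadlines of those of its two neighbours that are interior.
2. Find the first element $a$ whose successor $b$ satisfies $g_b(j,S_j)\le g_a(j,S_j)$, or take the last element if there is none. Return $i(a)$.

*Correctness.* Suppose $b$ is deleted at time $j$, with neighbours $a$ and $c$. By Lemma 4(1), $g_b\le\max(g_a,g_c)$ on the whole half-plane $t\le j$. So the deletion changes the answer to no remaining query.

After step 1, every interior element is needed between its neighbours at time $j$. By Lemma 4(2), once the values $g_a(j,S_j)$ fail to increase along the list, they strictly decrease from then on. Step 2 therefore finds their maximum, and it can be carried out by one descent of the search tree.

*Cost.* There are at most $p\le 2m-1$ deletions and $3p$ deadline computations. The batch takes $O(m\log m)$ steps and primitive calls, and $O(m)$ space.

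### 2.5 The primitives

**Least squares.** P1 is a quadratic inequality. With $i=i(a)$,

$$g_a(t,s)=w_i+\theta(s-S_i)-\theta^2(t-i)/4,$$

where $\theta$ is $2(s-S_i)/(t-i)$ clipped to $\Theta_a$. This gives P2. As a function of $s$, the difference $g_c-g_a$ has at most five polynomial pieces, each of degree at most two. This gives P3. All three primitives take $O(1)$ operations, which proves part (a).

**Integer data.** Take $U$ to be a positive integer. Every segment mean is a fraction with denominator at most $n$, and two distinct such fractions differ by at least $n^{-2}$. For $u=0,\dots,Un^2$, let $x_u$ be the unique such fraction in $[u/n^2,(u+1)/n^2)$ if there is one, and let $x_u=u/n^2$ otherwise. Any $x_u$ can be computed on demand by continued fractions in $O(\log(nU))$ steps.

Replace $\varphi$ by its piecewise linear interpolant at the points $x_u$. This changes no segment cost. The interpolant has the form (4), where $\Theta$ is the increasing sequence of chord slopes. Each chord is computed on demand from two values of $\varphi$.

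For P2, locate the chord containing $(s-S_i)/(t-i)$ by bisection and clip it to $\Theta_a$. For P1, the concave function $\psi_i-\psi_k$ peaks at the chord containing $\bar y(i,k)$, and we bisect on each side of the peak.

For P3, the breakpoints of $g_a(t,\cdot)$ are the sorted numbers $S_i+(t-i)x_u$ for a range of $u$. Locate $s^*$ among them by bisection, using the sign of $g_c-g_a$. Do the same for $g_c$, and solve the remaining linear equation.

Each primitive costs $O(\log^3(nU))$. This proves part (b). ∎

**Remark (finite precision).** In part (a), every decision is a fixed semialgebraic condition on $O(1)$ indices, data values, partial sums and weights. By quantifier elimination it reduces to $O(1)$ sign tests of fixed polynomials, so square roots can be avoided. Suppose the data and $\beta$ have $O(\log n)$ bits, and round each $w_i$ down to a multiple of $n^{-c-1}$. This loses at most $n^{-c-1}$ per segment. It gives a partition within $n^{-c}$ of optimal in $O(n\log^2 n)$ word operations.

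## 3. Proof of Theorem 2

We give tests that every useful cut position passes. We then show that a position passing them can be turned into a strict winner by a perturbation that barely changes the law of the data. Strict winners are few for deterministic reasons. The argument is in the spirit of the isolation arguments of smoothed analysis [16].

Assume $n\ge2$, and set

$$\eta=\Lambda^{-3},\qquad H=\Lambda^{14},\qquad \tau=\Lambda^{-15},\qquad \varepsilon=\Lambda^{-16}.$$

Note that $10\varepsilon\sqrt\beta\le\tau$.

### 3.1 Alive positions

Let $F(j)$ be the optimum of (1) for $y_1,\dots,y_j$. Then $F(0)=0$ and

$$F(j)=\min_{i<j}\{F(i)+R(i,j)+\beta\}. \tag{5}$$

Let $a_j$ be the smallest minimizer, and let $\nu_j=\bar y(a_j,j)$. For $\mu\in\mathbb R^d$ put

$$Z_k(\mu)=\sum_{l\le k}|y_l-\mu|^2-F(k),\qquad \Gamma_\mu(k,k')=(k'-k)\,|\bar y(k,k')-\mu|^2 .$$

For $k<k'$,

$$Z_{k'}(\mu)-Z_k(\mu)=\Gamma_\mu(k,k')+\big[F(k)+R(k,k')-F(k')\big]\ \ge\ \Gamma_\mu(k,k')-\beta. \tag{6}$$

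The bracket does not depend on $\mu$. Equality holds when $k$ is a minimizer in (5) for $k'$.

Call $i\le t$ *alive at time $t$* if $Z_i(\mu)=\max_{0\le k\le t}Z_k(\mu)$ for some $\mu$. These are the candidates kept by exact functional pruning [8], with all ties included.

If $i$ is a minimizer in (5), take $\mu=\bar y(i,j)$. Then (6) gives $Z_i(\mu)=Z_j(\mu)+\beta\ge Z_k(\mu)$ for all $k\le j$. So $i$ is alive at every time in $[i,j]$.

### 3.2 The tests

Consider a dyadic block $B=\{b\ell,\dots,(b+1)\ell-1\}$, where $\ell$ is a power of two and $t=t_B:=(b+3)\ell\le n$. Define the integer intervals

$$J=(t-\ell,\,t],\qquad \mathcal W=[\max(0,t-4\ell),\,t].$$

A *type* is a tuple $(\mu_0,m,u_0,\lambda)$ in which

- $\mu_0-\bar y(t-\ell,t)$ lies in a fixed $\varepsilon/\sqrt\ell$-net of the ball of radius $\sqrt{2\beta/\ell}$ about $0$;
- $m\in\{1,2,4,\dots,\ell\}$;
- $u_0$ lies in a fixed $\varepsilon$-net of the unit sphere;
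- $\lambda$ lies in a fixed $\varepsilon/\sqrt m$-net of $[0,\sqrt{\beta/m}]$.

With grid nets there are $O_d(\Lambda^{O(d)})$ types. Given a type, put

$$W_k=u_0\cdot(S_k-k\mu_0)-\lambda k .$$

A position $i\in B$ with $i\ge1$ *passes* for this type if $i-a_i\ge m$ and the following three conditions hold.

- **(T1)** $Z_k(\mu_0)\le Z_i(\mu_0)+\tau$ for all $k\in\mathcal W$.
- **(T2)** If $m>H$, then $\max_{|k-i|\le\rho}W_k\le W_i+\tau\sqrt\rho$ for $\rho=1,2,4,\dots,m$.
- **(T3)** If $m<\ell$, then $|\nu_i-\mu_0|\ge 1/(2\sqrt m)$, and the unit vector in the direction of $\nu_i-\mu_0$ is within $\tau$ of $u_0$.

Let $\mathcal L(B)$ be the set of positions that pass for some type, together with $0$ if $0\in B$.

Once $F(k)$ and $a_k$ are known for $k\le t$, all positions in $B$ can be tested in $O_d(\ell\log(2\ell))$ time per type. The window maxima in (T2) are computed by doubling.

**Lemma 5.** Every $i\in B$ that is alive at time $t$ belongs to $\mathcal L(B)$.

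*Proof.* Let $i\ge1$ be alive with parameter $\mu$. For $i\le k<k'\le t$ we have $Z_k(\mu)\ge Z_i(\mu)-\beta$ by (6), and $Z_{k'}(\mu)\le Z_i(\mu)$. Applying (6) again gives

$$\Gamma_\mu(k,k')\le2\beta\qquad(i\le k<k'\le t). \tag{7}$$

Applied to $J$, this lets us choose $\mu_0$ with $|\mu-\mu_0|\le\varepsilon/\sqrt\ell$.

*Test (T1).* On any subinterval of $\mathcal W$ we have $|\sqrt{\Gamma_\mu}-\sqrt{\Gamma_{\mu_0}}|\le2\varepsilon$. If either $\Gamma_\mu$ or $\Gamma_{\mu_0}$ is at most $2\beta$, they therefore differ by at most $10\varepsilon\sqrt\beta\le\tau$. When this holds for the interval between $i$ and $k$, (T1) follows from the identity in (6) and $Z_k(\mu)\le Z_i(\mu)$. By (7), the only remaining case is $k<i$ with $\Gamma_{\mu_0}(k,i)>2\beta$. Then (6) gives $Z_i(\mu_0)>Z_k(\mu_0)$ directly.

*Choice of $m$ and $u_0$.* Write $a=a_i$, $\nu=\nu_i$ and $\Delta=|\nu-\mu|$. Then

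$$0\le Z_i(\mu)-Z_a(\mu)=(i-a)\Delta^2-\beta .$$

In particular $\Delta>0$. Let $m$ be the largest power of two with $m\le\ell$ and $m\Delta^2\le\beta$, or let $m=1$ if there is none. Then $m\le i-a$. Let $u=(\nu-\mu)/\Delta$, and choose $u_0$ within $\varepsilon$ of $u$.

*Test (T3).* If $m<\ell$, then $2m\Delta^2>\beta\ge1$. Since $|\mu-\mu_0|\le\varepsilon/\sqrt m$, we get $|\nu-\mu_0|\ge1/(2\sqrt m)$. The direction of $\nu-\mu_0$ is within $2|\mu-\mu_0|/\Delta\le3\varepsilon$ of $u$, hence within $\tau$ of $u_0$.

*Test (T2).* Suppose $m>H$, so that $m\Delta^2\le\beta$. Choose $\lambda$ within $\varepsilon/\sqrt m$ of $\Delta/2$. For $k\ge a$,

$$F(k)\le F(a)+\beta+\sum_{a<l\le k}|y_l-\nu|^2, \tag{8}$$

with equality at $k=i$. Put $X_k=S_k-S_i-(k-i)\mu$. We have

$$|y-\mu|^2-|y-\nu|^2=2\Delta\,[u\cdot(y-\mu)-\Delta/2].$$

So for $|k-i|\le m$, inequality (8) gives

$$2\Delta\,[u\cdot X_k-(k-i)\Delta/2]\ \le\ Z_k(\mu)-Z_i(\mu)\ \le\ 0. \tag{9}$$

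We claim that $|X_k|\le2\sqrt{\beta|k-i|}$ in this range. For $k>i$ this follows from (7). For $k<i$, (6) gives $Z_k(\nu)\ge Z_a(\nu)-\beta=Z_i(\nu)$, and then $\Gamma_\nu(k,i)\le\beta$. Hence $\sqrt{\Gamma_\mu(k,i)}\le\sqrt\beta+\sqrt m\,\Delta\le2\sqrt\beta$, which proves the claim.

Replacing $(u,\mu,\Delta/2)$ by $(u_0,\mu_0,\lambda)$ in the bracket of (9) now yields

$$W_k-W_i\le\varepsilon|X_k|+\frac{2\varepsilon|k-i|}{\sqrt m}\le\tau\sqrt{|k-i|}.$$

This implies (T2). ∎

### 3.3 The lists are short

**Lemma 6.** Under (Cat) or (Gau), $\mathbb E|\mathcal L(B)|=O_d(\Lambda^{O(d)})$.

*Proof.* Condition on $(y_l)_{l\in J}$. This fixes the set of types and leaves the other observations independent. Fix a type and write $Z_k=Z_k(\mu_0)$. It suffices to show that the expected number of positions passing for this type is $\Lambda^{O(1)}$.

**Step 1: a deterministic count.** Put $M_i=\max(Z_i,Z_{i+1})$. Call a position $i\in B$ with $i\ge m$ *good* for a data sequence if the following hold.

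- **(G1)** If $m>H$, then $W_k<W_i$ whenever $H\le|k-i|\le m$.
- **(G2)** If $m<\ell$, then $M_i\ge Z_k+\tau$ for all $k\in\mathcal W$ with $k\le i-m$.
- **(G3)** If $m<\ell$, then $Z_k\le Z_{i+m}+3\beta$ for $i+m\le k\le t$.

Any $m$ consecutive integers contain at most $H$ good positions. This is trivial if $m\le H$. Otherwise (G1) forbids two good positions at a distance between $H$ and $m$. In particular, if $m=\ell$ there are at most $H$ good positions.

Suppose $m<\ell$. Choose good positions $i_1<\dots<i_N$ greedily from the left, with gaps at least $2m$. There are then at most $2HN$ good positions in all. If $N\ge2$, (G2) gives $M_{i_2}\ge Z_{i_1+m}+\tau$ and $M_{i_{s+1}}\ge M_{i_s}+\tau$. On the other hand, (G3) at $i_1$ gives $M_{i_N}\le Z_{i_1+m}+3\beta$. Hence $(N-1)\tau\le3\beta$. So for every data sequence,

$$\#\{\text{good positions}\}\le 2H(1+3\beta/\tau). \tag{10}$$

**Step 2: what the perturbation must achieve.** Fix $i\in B$ with $i\ge m$. We construct a random sequence $y'$ that agrees with $y$ outside $(i-m,i+m]$. That interval is disjoint from $J$. The construction will satisfy

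$$\mathbb P(y'\in E)\le\Lambda\,\mathbb P(y\in E)+n^{-2}\quad\text{for every event }E, \tag{11}$$

$$\mathbb P(i\text{ passes for }y\text{ but is not good for }y')\le n^{-2}. \tag{12}$$

Together these give $\mathbb P(i\text{ passes})\le\Lambda\,\mathbb P(i\text{ is good})+2n^{-2}$. Summing over $i$ and using (10) then proves the lemma.

Primes will denote quantities computed from $y'$. Suppose that $i$ passes for $y$.

Condition (G3) holds for every such $y'$. To see this, put $p=i+m$, and let $F^\circ(k)$ be the optimal cost of $y_{p+1},\dots,y_k$ alone. Inserting a cut at $p$ costs at most $\beta$, so

$$F(p)+F^\circ(k)-\beta\le F(k)\le F(p)+F^\circ(k).$$

Thus $Z_k-Z_p$ lies in an interval of length $\beta$ determined by the observations after $p$, which are unchanged. By (T1) and (6), $Z_k-Z_p\le\tau+\beta$. Hence $Z'_k-Z'_p\le\tau+2\beta\le3\beta$.

Also $Z'_k=Z_k$ for $k\le i-m$. By (T1), condition (G2) for $y'$ therefore follows from

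$$M'_i\ge Z_i+2\tau. \tag{13}$$

It remains to secure (11), condition (G1), and (13) when $m<\ell$.

**Step 3: model (Cat) with $m\le H$.** Here (G1) is vacuous. Replace $y_{i+1}$ by a letter $x$ maximizing

$$\chi(x)=|x-\mu_0|^2-|x-\nu_i|^2 .$$

This letter depends only on $y_1,\dots,y_i$. Given all the other observations, $y_{i+1}$ already equals it with probability at least $\kappa$. This proves (11).

The average of $\chi(y_l)$ over $(a_i,i]$ is $|\nu_i-\mu_0|^2$. If $i$ passes and $m<\ell$, then (T3) gives $\chi(x)\ge1/(4H)\ge2\tau$. Extending the last segment by one letter gives $Z'_{i+1}\ge Z_i+\chi(x)$. This proves (13).

**Step 4: model (Gau), or model (Cat) with $m>H$.** For $h=1,\dots,m$ put $p_h=\eta/\sqrt h$.

- Under (Gau), add $p_hu_0$ to $y_{i-h+1}$ and subtract it from $y_{i+h}$.
- Under (Cat), with probability $p_h$ overwrite $y_{i-h+1}$ by a fixed letter maximizing $u_0\cdot x$. With probability $p_h$, overwrite $y_{i+h}$ by a fixed letter minimizing $u_0\cdot x$. All these choices are independent.

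*Proof of (11).* Let $\Pi$ be the density of the law of $y'$ with respect to that of $y$, and let $q=10\Lambda$. This density is a product of independent factors. A factor $\pi$ with parameter $p_h$ satisfies

$$\mathbb E\,\pi^q\le\exp\!\big(q^2p_h^2/(2\kappa^2)\big).$$

Under (Gau) this is a direct calculation. Under (Cat) it follows from $\pi^q\le e^{q(\pi-1)}$ and Hoeffding's lemma, since $\mathbb E\pi=1$ and $|\pi-1|\le p_h/\kappa$.

Since $2\sum_hp_h^2\le4\Lambda\eta^2$, we get $\mathbb E\,\Pi^q\le e^{200/\Lambda}\le e^2$. Splitting according to whether $\Pi\le e$ gives

$$\mathbb P(y'\in E)\le e\,\mathbb P(y\in E)+e^{1-q}\,\mathbb E\,\Pi^q\le e\,\mathbb P(y\in E)+n^{-2}.$$

*Proof of (12).* Put

$$D_h^-=\sum_{i-h<l\le i}(y'_l-y_l),\qquad D_h^+=\sum_{i<l\le i+h}(y_l-y'_l).$$

We claim that, with probability at least $1-n^{-2}$,

$$u_0\cdot D_h^\pm\ge\kappa^2\eta\sqrt h\quad\text{for }\min(H,m)\le h\le m,\qquad\text{and}\qquad|D_m^-|\le6\eta\sqrt m. \tag{14}$$

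Under (Gau) this holds surely, because $\eta\sqrt h\le p_1+\dots+p_h\le2\eta\sqrt h$.

Under (Cat), the variance of $u_0\cdot x$ for a uniform letter $x$ is $1/r$. Its range over the letters is therefore at least $2/\sqrt r\ge2\kappa$. The opposite extreme letter occurs with probability at least $\kappa$ at each position. So $u_0\cdot D_h^\pm$ is a sum of independent variables in $[0,\sqrt2]$ with total mean at least $2\kappa^2\eta\sqrt h$. Since $\kappa^2\eta\sqrt H\ge\Lambda^2$, Chernoff's inequality bounds each failure probability by $e^{-\Lambda^2/6}$.

The number of overwritten positions on the left has mean at most $2\eta\sqrt m$. It exceeds $4\eta\sqrt m$ with probability at most $e^{-2\eta\sqrt m/3}\le e^{-\Lambda^2/6}$. Each overwrite moves an observation by at most $\sqrt2$. A union bound over at most $2n+1$ events proves the claim.

Now suppose that $i$ passes and (14) holds. If $m>H$ and $H\le h\le m$, then (T2) gives

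$$W'_{i\pm h}-W'_i=W_{i\pm h}-W_i-u_0\cdot D_h^\pm\le\tau\sqrt{2h}-\kappa^2\eta\sqrt h<0 .$$

This is (G1).

If $m<\ell$, bound $F'(i)$ by keeping the old partition and the old fitted value $\nu_i$. Since $a_i\le i-m$, only the last segment is affected. With (T3) and (14), this gives

$$Z'_i-Z_i\ge2(\nu_i-\mu_0)\cdot D_m^-\ge\kappa^2\eta-6\tau\eta\ge2\tau .$$

This is (13), and (12) follows. ∎

### 3.4 The algorithm

Compute $F(1),F(2),\dots$ in order. Build $\mathcal L(B)$ as soon as $F(t_B)$ is known. Building all the lists takes $O_d(n\Lambda^{O(d)})$ time.

When computing $F(j)$, call $B$ *ready* if $t_B\le j-1$. The maximal ready blocks cover $\{0,\dots,j-4\}$. There are at most three of each length, because such a block satisfies $(b+3)\ell\le j-1<(b+6)\ell$.

Minimize (5) over the lists of these blocks and the last three positions. By Section 3.1 and Lemma 5, this set contains every minimizer, for every input. By Lemma 6 its expected size is $O_d(\Lambda^{O(d)})$.

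The same set contains every position alive at time $j-1$. This gives the statement about functional pruning and completes the proof of Theorem 2. ∎

**Remark (model-selection penalties).** Penalties of the form $\mathrm{pen}(D)=D(c_1+c_2\ln(n/D))$ are also common; compare [1, Theorem 3]. Let $c_1\ge1$ and $c_2>0$, and put

$$\mathrm{pen}^*(D)=\min_{x\in\{1,2,4,\dots\},\ x\le n}\big[(c_1+c_2\ln(n/x))D+c_2x\big].$$

The inequality $D\ln(x/D)\le x$, and the choice $x\le D<2x$, give

$$\mathrm{pen}(D)\le\mathrm{pen}^*(D)\le\mathrm{pen}(D)+2c_2D .$$

The criterion with penalty $\mathrm{pen}^*$ is minimized exactly by solving $O(\log n)$ instances of (1). Theorems 1(a) and 2 thus cover it at the cost of one more logarithm, with no cap on the number of segments.

## 4. Proof of Theorem 3

**(a)** We use the lifting of [13] and the following result of Agarwal and Matoušek [17]. Let $p\ge4$ be fixed, let $k=\lfloor p/2\rfloor$, and let $m\le M\le m^k$. An intersection of $m$ halfspaces in $\mathbb R^p$ can be preprocessed in time $O(M^{1+\delta})$ so that the first bounding hyperplane hit by a ray starting inside it is found in time $O(m^{1+\delta}/M^{1/k})$.

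In the batch problem, the inequality $z\ge w_i+|S_j-S_i|^2/(j-i)$ is equivalent to

$$(zj-|S_j|^2)-iz-w_ij+2S_i\cdot S_j+(w_ii-|S_i|^2)\ge0 .$$

Each site thus imposes a halfspace condition on the point $(zj-|S_j|^2,\,z,\,j,\,S_j)\in\mathbb R^{d+3}$. As $z$ decreases from a large value, this point moves along a ray. The first hyperplane it hits identifies an optimal site.

Taking $M=m^{2k/(k+1)}$ solves the batch in time $O(m^{2-2/(k+1)+\delta})$, after renaming $\delta$. The recursion of Section 2.1 finishes the proof.

**(b)** We have $|x-x'|^2-\rho^2=(|x|^2,1,-2x)\cdot(1,|x'|^2-\rho^2,x')$. It therefore suffices to decide whether $a_u\cdot b_v>0$ for some $u,v$, given vectors $a_1,\dots,a_N,b_1,\dots,b_N\in\mathbb R^{p+2}$ of norm at most $M$.

Put $T=N+1$ and $\gamma=1/(15MT^2)$, and set $a_0=a_T=b_0=b_T=0$. For $0\le u,v\le T$, define points of $\mathbb R^{p+6}$ by

$$P_{T-u}=\Big(\tfrac u{\sqrt T},\ \sqrt{\tfrac{u(T-u)}T-\gamma^2|a_u|^2},\ 0,\ 0,\ \gamma a_u\Big),$$

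$$P_{T+v}=\Big(0,\ 0,\ \tfrac v{\sqrt T},\ \sqrt{\tfrac{v(T-v)}T-\gamma^2|b_v|^2},\ -\gamma b_v\Big).$$

Let $y_l=P_l-P_{l-1}$ for $1\le l\le 2T$, and let $\beta=1$. Minimizing (1) is the same as maximizing the sum of the segment gains $|P_j-P_i|^2/(j-i)-1$.

Direct calculation gives

$$|P_{T+v}-P_{T-u}|^2=u+v+2\gamma^2a_u\cdot b_v,$$

$$|P_{T-u}-P_0|^2=T-u,\qquad|P_{2T}-P_{T+v}|^2=T-v .$$

The remaining segments have both ends strictly inside one half, with indices $1\le u<u'\le N$. Put $x=u(T-u')\ge1$. When $\gamma=0$, the squared distance between the ends falls short of $u'-u$ by

$$\frac2T\Big(\sqrt{x\,(x+T(u'-u))}-x\Big)\ge\frac{2(\sqrt3-1)}T>\frac1T .$$

With our value of $\gamma$, each point moves by at most $\sqrt2\,\gamma M$. The squared distance therefore changes by at most $6\gamma M\sqrt T+9\gamma^2M^2<1/T$. So these segments have negative gain.

If all $a_u\cdot b_v\le0$, no segment has positive gain. If some $a_u\cdot b_v>0$, the partition with cuts $T-u$ and $T+v$ has positive total gain. Whether the optimal gain is positive therefore decides the problem. ∎

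A near-linear worst-case algorithm for (1) in every fixed dimension would thus give one for the furthest-pair decision problem in every fixed dimension. I know of no such algorithm; see [18] for that problem's relation to Orthogonal Vectors.

## 5. Limitations

The exponent of $\Lambda$ in Theorem 2 is large and has not been optimized, so that algorithm is not proposed as practical. Theorem 2 covers least squares, not the multinomial likelihood. It remains open whether Theorem 1(a) can be improved to $O(n\log n)$, and whether near-linear worst-case time is possible for $d=2$ or $d=3$.
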